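# A nearly exponential upper bound for Folkman numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Folkman number $f(k)$ is the least order of a $K_{k+1}$-free graph in which every red/blue edge-colouring contains a monochromatic $K_k$. We give an explicit construction showing that $f(k)\le 2^{O(k\log k)}$. The best previous upper bound was $2^{O(k^3)}$. Since $f(k)\ge 2^{k/2}$, our result determines $\log f(k)$ up to a logarithmic factor. We also answer a question of Clemens and Person by showing that the smallest minimum degree of a minimal Ramsey hypergraph for $K_t^{(3)}$ is $2^{\Theta(t)}$.

## 1. Introduction

A graph or hypergraph $G$ is *$r$-Ramsey* for $F$ if every $r$-colouring of its edges contains a monochromatic copy of $F$. Let $R_r(k)$ be the least $n$ such that $K_n$ is $r$-Ramsey for $K_k$. A basic question is how locally sparse a Ramsey graph can be, and at what cost. We treat two forms of this question.

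### Folkman numbers

Folkman [9] proved in 1970 that for every $k$ some $K_{k+1}$-free graph is $2$-Ramsey for $K_k$. Nešetřil and Rödl [11] extended this to any number of colours. Let $f(k)$ be the least order of such a graph for two colours.

These proofs give tower-type bounds on $f(k)$. Doubly exponential bounds were found by Conlon and Gowers and by Rödl, Ruciński and Schacht (see [12]). Using hypergraph containers, Rödl, Ruciński and Schacht [12] then proved $f(k)\le 2^{O(k^4\log k)}$. The best previous bound is due to Balogh and Samotij [3]:
$$f(k)\le 2^{O(k^3)}.$$
From below, $f(k)\ge R_2(k)\ge 2^{k/2}$ by Erdős [8]. Rödl, Ruciński and Schacht asked whether $\log f(k)$ is linear in $k$; see also [6, §3.2]. We show that it is linear up to a logarithmic factor.

**Theorem 1.** *There is an absolute constant $C$ such that $f(k)\le k^{Ck}$ for all $k\ge 3$. In particular, $f(k)=2^{k^{1+o(1)}}$.*

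The graphs are explicit. They are also robust: every subset containing at least a $10^{-6}k^{-4}$ fraction of the vertices induces a graph that is $2$-Ramsey for $K_k$.

### Minimal Ramsey hypergraphs

An $r$-Ramsey hypergraph is *minimal* if no proper subhypergraph is $r$-Ramsey. Let $s_{r,1}(K_t^{(3)})$ be the smallest minimum vertex degree of a minimal $r$-Ramsey $3$-uniform hypergraph for $K_t^{(3)}$. Clemens and Person [5] proved
$$\binom{R_r(t-1)}{2}\le s_{r,1}(K_t^{(3)})\le r^{20rt^4},$$
and asked for the right order of the exponent when $r=2$. We show that their lower bound is correct up to a fixed power.

**Theorem 2.** *For all $r\ge2$ and $t\ge4$, we have $s_{r,1}(K_t^{(3)})\le R_r(t-1)^{40}$. In particular, $s_{r,1}(K_t^{(3)})=2^{\Theta(t)}$ for each fixed $r$.*

The short proof, in Section 5, is independent of Theorem 1.

### The idea behind Theorem 1

The usual proof of Ramsey's theorem repeatedly chooses a vertex and passes to its red or blue neighbourhood. It builds a clique of order about $2k$, so it cannot be run in a $K_{k+1}$-free graph.

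We instead choose two *non-adjacent* vertices $u,u'$ at once, and keep the vertices joined to $u$ in red and to $u'$ in blue. A monochromatic $K_{k-1}$ among these extends to a monochromatic $K_k$, whatever its colour. Our graph comes from a digraph in which suitable pairs $u,u'$ have as their common out-neighbourhood a blow-up of the corresponding digraph for $k-1$. This allows induction.

Each step keeps only a $k^{-O(1)}$ fraction of the candidates, but these losses do not accumulate. A dense set is spread almost evenly over the classes of a typical blow-up, and we need only one surviving vertex from a class. Collapsing the classes therefore restores the density. If the step cannot be performed, then one colour is very sparse on a large set, and a random clique avoids it.

Bounding the clique number of an orthogonality graph by a dimension is a familiar idea; see Alon and Krivelevich [1]. One-sided orthogonality on an ordered vertex set appears in the Ramsey constructions of Kostochka, Pudlák and Rödl [10] and of Bradač [4].

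## 2. The construction

All vector spaces are over $\mathbb F_q$, where $q$ is an odd prime. All implied constants are absolute.

A *symplectic space* is a finite-dimensional space $V$ with a nondegenerate alternating form $\omega$. Its isometry group is $\mathrm{Sp}(V)$. We use **Witt's theorem** [2, Ch. III]: every injective form-preserving linear map from a subspace of $V$ into $V$ extends to an isometry of $V$. We also use repeatedly that an invariant probability distribution on a single orbit is uniform.

A *point* is a $1$-dimensional subspace. A *plane* always means a $2$-dimensional subspace on which $\omega$ vanishes.

Fix a $4$-dimensional symplectic space $S$ and a plane $L\subset S$. A *frame* in $V$ is a form-preserving linear map $v:S\to V$. Such a map is automatically injective. Let $\Omega(V)$ be the set of frames, and put
$$U_v=v(S),\qquad X_v=v(L).$$
The *density* of $A\subseteq\Omega(V)$ is $|A|/|\Omega(V)|$. Define *arcs* between frames by
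$$u\to v\quad\Longleftrightarrow\quad X_u\perp U_v .$$
A *chain* is a sequence $(v_1,\dots,v_m)$ with $v_i\to v_l$ whenever $i<l$.

Given $A\subseteq\Omega(V)$ and any linear order $<$ on $A$, let $G(A,<)$ be the graph on $A$ in which $u<v$ are adjacent exactly when $u\to v$. Its cliques are the increasing chains in $A$.

**Lemma 3.** *If $(v_1,\dots,v_m)$ is a chain, then $U_{v_1}+\dots+U_{v_m}$ is nondegenerate of dimension $4m$. Hence $G(A,<)$ is $K_{k+1}$-free when $\dim V=4k$.*

*Proof.* We show by induction on $m$ that if $w_i\in U_{v_i}$ and $w=\sum_i w_i$ is orthogonal to every $U_{v_l}$, then all $w_i$ vanish. This gives both directness and nondegeneracy.

The plane $X_{v_1}$ is orthogonal to $w$ and to $w_2,\dots,w_m$. Hence $w_1\in U_{v_1}\cap X_{v_1}^\perp=X_{v_1}$. It follows that $w-w_1$ is orthogonal to $U_{v_2},\dots,U_{v_m}$, so $w_2=\dots=w_m=0$ by induction. Now $w_1\perp U_{v_1}$, and so $w_1=0$. ∎

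**Twins.** Two planes $X,X'$ are *twins* if $\dim(X\cap X')=1$ and $\omega$ does not vanish identically on $X+X'$. Equivalently, $X=\langle e,x\rangle$ and $X'=\langle e,x'\rangle$ with $\omega(x,x')=1$. Two frames $u,u'$ are *twins* if $X_u,X_{u'}$ are twins.

By Witt's theorem, $\mathrm{Sp}(V)$ is transitive on frames, on planes, and on ordered pairs of twin planes. In particular, every plane equals $X_u$ for the same number of frames $u$.

**Quotients and fibres.** Suppose $\dim V\ge8$. Let $T$ be either a plane $X$ or the sum $X+X'$ of two twin planes. Its radical $\operatorname{rad}T=T\cap T^\perp$ is $X$ in the first case and $X\cap X'$ in the second. In both cases
$$V_T=T^\perp/\operatorname{rad}T$$
is a symplectic space of dimension $\dim V-4$.

A frame $v$ with $U_v\perp T$ projects to a frame $\bar v\in\Omega(V_T)$. Every linear lift to $T^\perp$ of a frame of $V_T$ is a frame. Thus the projection is onto, and its *fibres* are the sets $v+\operatorname{Hom}(S,\operatorname{rad}T)$, which all have the same size. For frames $v,w$ orthogonal to $T$,
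$$v\to w\quad\Longleftrightarrow\quad \bar v\to\bar w. \tag{1}$$
For $A\subseteq\Omega(V)$, write $d_A(T,v)$ for the proportion of the fibre containing $v$ that lies in $A$.

**Lemma 4.** *Let $\dim V=4j\ge8$, and let $(v_1,\dots,v_j)$ be a uniformly random chain.*

1. *Given $v_1$, the projections $(\bar v_2,\dots,\bar v_j)$ form a uniformly random chain in $V_{X_{v_1}}$. Given $v_1$ and these projections, $v_2,\dots,v_j$ are independent and uniform in their fibres.*
2. *For $1<i<l$, the triple $(v_1,v_i,v_l)$ is a uniformly random chain of length three.*
3. *For $i<l$, the pair $(v_i,v_l)$ is a uniformly random arc.*

*Proof.* Chains of length $j$ exist because $V$ is an orthogonal sum of $j$ copies of $S$. Part 1 follows from (1) and the equality of the fibre sizes. By transitivity, $v_1$ is uniform, and given $v_1$ each $\bar v_l$ is uniform. This gives part 3 for $i=1$, and completes the case $j=2$.

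Now use induction on $j$, and let $1<i<l$. Given $v_1$, the pair $(\bar v_i,\bar v_l)$ is a uniform arc of the quotient, which gives part 2. For any arc $v\to w$, the frames $u$ with $u\to v$ and $u\to w$ are those with $X_u\subseteq(U_v+U_w)^\perp$. By Lemma 3, this subspace is nondegenerate of dimension $4j-8$. So the number of such $u$ does not depend on the arc, and part 3 follows from part 2. ∎

## 3. Three mixing estimates

Inner products and norms of functions are taken with respect to the uniform probability measure. We identify a random walk with its transition operator.

The operator norm of a symmetric matrix is at most its largest absolute row sum. Hence, if the steps of two symmetric walks differ by at most $\varepsilon$ in total variation from every starting point, then the two operators differ by at most $2\varepsilon$ in norm.

**Lemma 5 (twins).** *Let $W$ be a symplectic space of dimension $n\ge4$, and let $g,g'$ be $[0,1]$-valued functions on its planes. For a uniformly random pair $(X,X')$ of twin planes in $W$,*
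$$\mathbb E\,g(X)g'(X')=(\mathbb Eg)(\mathbb Eg')+O(1/q).$$

*Proof.* For a point $p$, let $Bg(p)$ be the average of $g$ over the planes containing $p$. The walk $BB^*$ on points stays at $p$ with probability $1/(q+1)$, and otherwise moves to a uniformly random other point of $p^\perp$. It is therefore within $O(1/q)$ in norm of the walk $Q$ that moves from $p$ to a uniformly random point of $p^\perp$.

A hyperplane has $d=(q^{n-1}-1)/(q-1)$ points, and two distinct hyperplanes share $d-q^{n-2}$ points. Thus
$$d^2Q^2=q^{n-2}I+(d-q^{n-2})J,$$
where $J$ is the all-ones matrix. On functions of mean zero, $Q$ has norm $q^{(n-2)/2}/d\le1/q$. Consequently $B$ has norm $O(q^{-1/2})$ on functions of mean zero, and
$$\langle Bg,Bg'\rangle=(\mathbb Eg)(\mathbb Eg')+O(1/q).$$

The left side is the mean of $g(X)g'(X')$ for two independent planes through a random point $p$. These planes correspond to two independent points of the symplectic space $p^\perp/p$. They are twins exactly when those points are not orthogonal, which has probability at least $1-1/q$. Conditioned on this event, the pair is uniform among twins. ∎

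**Lemma 6 (subspaces).** *Let $A\subseteq\Omega(V)$ have density $a$. Let $W$ be a random nondegenerate subspace of dimension at least $4$ whose law is $\mathrm{Sp}(V)$-invariant. Let $a(W)$ be the proportion of the frames $u\in\Omega(V)$ with $X_u\subseteq W$ that lie in $A$. Then*
$$\mathbb E\,(a(W)-a)^2=O(1/q).$$

*Proof.* Let $g(X)$ be the proportion of the frames with $X_u=X$ that lie in $A$. Then $a(W)$ is the average of $g$ over the planes of $W$, and $\mathbb E\,a(W)=a$.

A random pair of twins in the random subspace $W$ is a uniformly random pair of twins in $V$. Applying Lemma 5 first in $W$ and then in $V$ gives
$$\mathbb E\,a(W)^2=\mathbb E\,g(X)g(X')+O(1/q)=a^2+O(1/q).\qquad∎$$

The next estimate is the one that restores the density in our induction.

**Lemma 7 (fibres).** *Let $\dim V=n\ge8$, and let $A\subseteq\Omega(V)$ have density $a$. Let $T$ be either a uniformly random plane or the sum of a uniformly random pair of twin planes. Given $T$, let $v$ be a uniformly random frame with $U_v\perp T$. Then*
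$$\mathbb E\,(d_A(T,v)-a)^2=O(q^{-1/8}).$$

*Proof.* Put $g=1_A-a$. For a linear functional $c\in S^*$ and a vector $e\in U_v^\perp$, write $v+ce$ for the frame $s\mapsto v(s)+c(s)e$. Define
$$h(v,e)=\mathbb E_{c\in S^*}\,g(v+ce),\qquad P_cg(v)=\mathbb E_{e\in U_v^\perp}\,g(v+ce).$$
For fixed $c$, the map $(v,e)\mapsto(v+ce,e)$ permutes the pairs with $e\perp U_v$. The step from $v$ to $v+ce$ is reversed by $-e$, so $P_c$ is a symmetric walk.

In the experiment of the lemma, also choose a uniformly random nonzero $e\in\operatorname{rad}T$. Then
$$d_A(T,v)-a=\mathbb E[h(v,e)\mid T,\bar v].$$
By Witt's theorem, $(v,e)$ is uniform among the pairs with $0\ne e\perp U_v$. Allowing $e=0$ changes the mean of $h^2$ by $O(q^{-4})$. Applying Jensen's inequality, expanding $h^2$ and using the permutation above, we obtain
$$\mathbb E\,(d_A(T,v)-a)^2\le \mathbb E_{c\in S^*}\langle g,P_cg\rangle+O(q^{-4}). \tag{2}$$

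For a subspace $E\subseteq S$, let $\Pi_E$ be the walk that replaces $v$ by a uniformly random frame with the same restriction to $E$. It is an orthogonal projection, and $\Pi_0$ is the projection onto the constants. If $H\subset S$ is a hyperplane and $s\notin H$, then $\Pi_H$ replaces $v(s)$ by a uniformly random element of $v(s)+v(H)^\perp$. This affine space has $q^{n-3}$ elements.

**Claim A.** *If $c\ne0$ and $H=\ker c$, then $\|P_c^2-\Pi_H\|=O(q^{-4})$.*

Choose $s$ with $c(s)=1$. Start at $v$, and put $x=v(s)$ and $Z=x+v(H)^\perp$. Both walks fix $v|_H$, so we may view them as walks on $Z$. From any $z\in Z$, the walk $P_c$ moves to one of the $q^{n-4}$ elements of $Z$ orthogonal to $z$, chosen uniformly.

If $y\in Z\setminus U_v$, then $v(H)$, $x$ and $y$ span a $5$-dimensional space. Hence exactly $q^{n-5}$ elements of $Z$ are orthogonal to both $x$ and $y$. The probability of moving from $x$ to $y$ in two steps is therefore
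$$q^{n-5}/q^{2(n-4)}=1/|Z|.$$
Since $|Z\cap U_v|=q$, the two distributions differ by at most $q/|Z|\le q^{-4}$ in total variation. This proves Claim A.

**Claim B.** *Let $H\subset S$ be a hyperplane, and let $E$ be a proper subspace of $S$ with $E\not\subseteq H$. Then $\|\Pi_H\Pi_E-\Pi_{H\cap E}\|=O(1/q)$.*

Put $E_0=H\cap E$ and $D=\Pi_H\Pi_E-\Pi_{E_0}$. Then
$$D^*D=\Pi_E\Pi_H\Pi_E-\Pi_{E_0}.$$
It suffices to show that the steps of these two symmetric walks differ by $O(q^{-2})$ in total variation.

Fix $s\in E\setminus H$, start at $v$, and put $x=v(s)$. Each walk ends at a frame $v'$ that agrees with $v$ on $E_0$. Given $y=v'(s)$, the frame $v'$ is uniform among those with the resulting restriction to $E$. So we only need to compare the two laws of $y$.

Both laws are supported on $Y=x+v(E_0)^\perp$, and both are invariant under the pointwise stabiliser of $v(E)$ in $\mathrm{Sp}(V)$. By Witt's theorem, the orbits of this group on $Y\setminus v(E)$ are the level sets of $y\mapsto\omega(x,y)$. It therefore suffices to check two facts for each law:

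- $\Pr(y\in v(E))=O(q^{-2})$;
- the law of $\omega(x,y)$ is within $O(q^{-2})$ of uniform in total variation.

For $\Pi_E\Pi_H\Pi_E$, condition on the frame $\tilde v$ reached after the first step. Then $y$ is uniform on $x+\tilde v(H)^\perp$. This set has at least $q^5$ elements, whereas $|v(E)|\le q^3$. Moreover, $\omega(x,\cdot)$ is a nonconstant affine function on it, because $x\notin\tilde v(H)$. Both facts follow.

For $\Pi_{E_0}$, Witt's theorem shows that $y$ is uniform on $Y\setminus v(E_0)$. Here $|Y|\ge q^6$, and $\omega(x,\cdot)$ is nonconstant on $Y$ because $x\notin v(E_0)$. Again both facts follow. This proves Claim B.

Let $\Pi$ be the average of $\Pi_H$ over all hyperplanes $H\subset S$. Four independent random hyperplanes $H_1,\dots,H_4$ have zero intersection with probability $1-O(1/q)$. When they do, three applications of Claim B give
$$\|\Pi_{H_4}\Pi_{H_3}\Pi_{H_2}\Pi_{H_1}-\Pi_0\|=O(1/q).$$
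Hence $\|\Pi^4-\Pi_0\|=O(1/q)$. Since $\Pi$ is self-adjoint, its norm on functions of mean zero is $O(q^{-1/4})$.

Finally, $g$ has mean zero and $\|g\|\le1$. By Cauchy–Schwarz and Claim A,
$$\big(\mathbb E_{c\ne0}\langle g,P_cg\rangle\big)^2\le\mathbb E_{c\ne0}\langle g,P_c^2g\rangle=\langle g,\Pi g\rangle+O(q^{-4})=O(q^{-1/4}).$$
The term $c=0$ contributes at most $q^{-4}$ to (2), and the lemma follows. ∎

From now on, put
$$\lambda=C_0q^{-1/8},$$
where the absolute constant $C_0\ge1$ is large enough that the error terms in Lemmas 5, 6 and 7 are all at most $\lambda$ in absolute value.

## 4. Proof of Theorem 1

We first show that a dense set contains a clique avoiding any given sparse set of arcs.

**Lemma 8.** *Let $\dim V=4j$ with $2\le j\le k$. Let $A\subseteq\Omega(V)$ be a linearly ordered set of density $a$, where*
$$\sqrt\lambda<\frac{a^3}{64k^5}. \tag{3}$$
*Let $F$ consist of at most an $a^2/(64k^2)$ fraction of all arcs on $\Omega(V)$. Then $A$ contains an increasing chain of length $j$ with no arc in $F$.*

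*Proof.* We have $|A|\ge aq\ge a/\lambda\ge k$. So we can split $A$ into consecutive intervals $A_1<\dots<A_j$ with densities $a_i\ge a/(2k)$. For $i<l$, let $F_{il}=F\cap(A_i\times A_l)$, and let $\varphi_{il}$ be the fraction of all arcs that lie in $F_{il}$. Then
$$\sum_{i<l}\varphi_{il}\le \frac{a^2}{64k^2}.$$

Take a uniformly random chain $(v_1,\dots,v_j)$ in $\Omega(V)$. Let $\mathcal E$ be the event that
$$v_1\in A_1\quad\text{and}\quad d_{A_i}(X_{v_1},v_i)\ge a_i/2\ \text{ for all } i\ge2.$$
This event depends only on $v_1$ and the projections $\bar v_2,\dots,\bar v_j$. By Lemmas 4 and 7, Chebyshev's inequality and (3),
$$\Pr(\mathcal E)\ge a_1-\sum_{i\ge2}\frac{4\lambda}{a_i^2}\ge a_1-\frac{16k^3\lambda}{a^2}\ge\frac{a_1}{2}.$$

When $\mathcal E$ holds, put $w_1=v_1$. For each $i\ge2$, independently choose $w_i$ uniformly from the elements of $A_i$ in the fibre of $v_i$. By (1), the sequence $(w_1,\dots,w_j)$ is an increasing chain in $A$. Compared with a uniform choice from the whole fibre, this choice multiplies the probability of each possible value of $w_i$ by at most $2/a_i$. Lemma 4 therefore gives, for $l\ge2$,
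$$\Pr\big(\mathcal E,\ (w_1,w_l)\in F\big)\le\frac{2}{a_l}\varphi_{1l},$$
and, for $2\le i<l$,
$$\Pr\big(\mathcal E,\ (w_i,w_l)\in F\big)\le\frac{4}{a_ia_l}\Pr\big(v_1\in A_1,\ (v_i,v_l)\in F_{il}\big).$$

In the second case $j\ge3$. Given $(v_i,v_l)$, the frame $v_1$ is uniform among those with $X_{v_1}\subseteq W=(U_{v_i}+U_{v_l})^\perp$. This subspace is nondegenerate of dimension $4j-8\ge4$, and its law is invariant. By Lemma 6 and Cauchy–Schwarz, the conditional probability that $v_1\in A_1$ differs from $a_1$ by at most $\sqrt\lambda$ on average. Thus
$$\Pr\big(v_1\in A_1,\ (v_i,v_l)\in F_{il}\big)\le a_1\varphi_{il}+\sqrt\lambda.$$

In both cases, we obtain
$$\Pr\big(\mathcal E,\ (w_i,w_l)\in F\big)\le\frac{16k^2}{a^2}\big(a_1\varphi_{il}+\sqrt\lambda\big).$$
Summing over all $i<l$ and using (3), the probability that $\mathcal E$ holds and the chain has an arc in $F$ is at most
$$\frac{a_1}{4}+\frac{8k^4\sqrt\lambda}{a^2}<\frac{a_1}{4}+\frac{a}{8k}\le\frac{a_1}{2}.$$
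This is less than $\Pr(\mathcal E)$, so some outcome gives the required chain. ∎

Fix $k\ge3$, and set
$$\delta=\frac1{200k^2},\qquad \alpha=\frac1{10^6k^4}.$$
Note that $\alpha\le\delta^2/24$. By Bertrand's postulate, we can choose an odd prime $q=O(k^{288})$ for which $\lambda\le\alpha^9$.

**Proposition 9.** *Let $\dim V=4j$ with $1\le j\le k$. Let $A\subseteq\Omega(V)$ have density at least $\alpha$, and let $<$ be any linear order on $A$. Then every red/blue colouring of the edges of $G(A,<)$ contains a monochromatic $K_j$.*

*Proof.* We use induction on $j$. The case $j=1$ is trivial. Let $j\ge2$, and let $a\ge\alpha$ be the density of $A$.

For $v\in A$, consider all frames $u\in\Omega(V)$ with $u\to v$. Let $\rho(v)$ be the proportion of them for which $u\in A$, $u<v$ and $uv$ is red. Define $\beta(v)$ in the same way for blue.

**Case 1: one colour is sparse on a large set.** Suppose that
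$$A'=\{v\in A:\beta(v)\le\delta a\}$$
has density $a'\ge a/3$. All frames have the same in-degree. Hence the fraction of all arcs that give blue edges inside $A'$ is at most
$$a'\delta a\le3\delta(a')^2\le\frac{(a')^2}{64k^2}.$$
Also,
$$\sqrt\lambda\le10^{-9}k^{-6}\alpha^3<\frac{(a')^3}{64k^5}.$$
By Lemma 8, $A'$ contains a red $K_j$. The same argument applies with the colours exchanged.

**Case 2: both colours are common.** If Case 1 applies to neither colour, then
$$A_0=\{v\in A:\rho(v)>\delta a\ \text{ and }\ \beta(v)>\delta a\}$$
has density at least $a/3$.

Choose $(u,u',v)$ uniformly among the triples of frames in which $u,u'$ are twins, $u\to v$ and $u'\to v$. Put $T=X_u+X_{u'}$. By transitivity, $v$ is uniform. Every twin pair has the same number of common out-neighbours, so $(u,u')$ is a uniform pair of twin frames. Given this pair, $v$ is uniform among the frames orthogonal to $T$.

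Call the triple *good* if $u,u',v\in A$, both $u$ and $u'$ precede $v$, the edge $uv$ is red, and the edge $u'v$ is blue.

Given $v$, the planes $X_u,X_{u'}$ form a uniform pair of twins in $U_v^\perp$, a symplectic space of dimension $4j-4\ge4$. Given $v$ and these planes, $u$ and $u'$ are independent and uniform among the frames with the respective planes. For $v\in A_0$ and a plane $X\subseteq U_v^\perp$, let $g(X)$ be the proportion of the frames with plane $X$ that are earlier red neighbours of $v$ in $G(A,<)$. Define $g'(X)$ similarly for blue. Then $\mathbb Eg=\rho(v)$ and $\mathbb Eg'=\beta(v)$, so Lemma 5 gives
$$\Pr(\text{good})\ge\frac a3\big(\delta^2a^2-\lambda\big). \tag{4}$$

For twins $u,u'\in A$, define
$$A(u,u')=\{\bar v:(u,u',v)\text{ is good}\}\subseteq\Omega(V_T),$$
and let $\sigma$ be the largest density of any such set. We now bound $\Pr(\text{good})$ from above in terms of $\sigma$.

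Lemma 5 gives $\Pr(u,u'\in A)\le a^2+\lambda\le2a^2$. Lemma 7 and Chebyshev's inequality give $\Pr(d_A(T,v)>2a)\le\lambda/a^2$. For fixed twins $u,u'\in A$, a good triple requires $\bar v\in A(u,u')$, which has probability at most $\sigma$. It also requires $v\in A$, which has conditional probability $d_A(T,v)$ given $\bar v$. Therefore
$$\Pr(\text{good})\le2a^2\cdot\sigma\cdot2a+\frac{\lambda}{a^2}. \tag{5}$$

Since $\lambda\le\alpha^6\le\delta^2a^5/24$, inequalities (4) and (5) imply
$$4a^3\sigma\ge\frac{\delta^2a^3}{3}-\frac{2\lambda}{a^2}\ge\frac{\delta^2a^3}{4}.$$
The density $a$ cancels, and we obtain $\sigma\ge\delta^2/16\ge\alpha$.

Fix twins $u,u'$ attaining $\sigma$. For each $y\in A(u,u')$, choose one frame $\iota(y)$ in the fibre over $y$ such that $(u,u',\iota(y))$ is good. Order $A(u,u')$ by pulling back the order on $A$ along $\iota$. By (1), the map $\iota$ embeds $G(A(u,u'),<)$ into $G(A,<)$, so the colouring pulls back as well.

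Since $\dim V_T=4(j-1)$, induction gives a monochromatic $K_{j-1}$ in the image of $\iota$. If it is red, add $u$. If it is blue, add $u'$. In either case we obtain a monochromatic $K_j$. ∎

*Proof of Theorem 1.* Take $V=\mathbb F_q^{4k}$ with the standard symplectic form, and order $\Omega(V)$ lexicographically. The graph $G(\Omega(V),<)$ is $K_{k+1}$-free by Lemma 3, and it is $2$-Ramsey for $K_k$ by Proposition 9. A frame is determined by four vectors of $V$, so the graph has at most $q^{16k}=k^{O(k)}$ vertices. ∎

## 5. Proof of Theorem 2

We use the following gadget theorem.

**Theorem (Clemens and Person [5, Theorem 8]).** *Let $r\ge2$ and $t\ge4$. Let $c$ be an $r$-colouring of the edges of a $3$-uniform hypergraph $H$ with no monochromatic $K_t^{(3)}$. Then there is a $3$-uniform hypergraph $\mathcal H\supseteq H$ with two properties. First, $\mathcal H$ is not $r$-Ramsey for $K_t^{(3)}$. Second, every $r$-colouring of $\mathcal H$ without a monochromatic $K_t^{(3)}$ agrees with $c$ on $H$, up to a permutation of the colours.*

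We build $H$ from randomly partitioned blocks, in the spirit of the vertex Folkman constructions of Dudek and Rödl [7]. Put
$$\ell=t-1,\qquad R=R_r(\ell),\qquad N=R^{20},\qquad M=R^{46}.$$
Since $R\ge\max\{6,r,2^{\ell/2}\}$, we have $re^\ell\le R^4$.

A *block* is a triple $(B,i,\chi)$, where $B$ is an $R$-subset of $[N]$, $i\in[r]$ is a colour, and $\chi:B\to[\ell]$ is a map. Choose $M$ blocks independently and uniformly at random.

Let $\psi$ be an $r$-colouring of the pairs of $[N]$. Say that $(B,i,\chi)$ *catches* $\psi$ if $B$ contains an $\ell$-set on which $\chi$ is injective and all of whose pairs have colour $i$. Every $R$-set contains a monochromatic $\ell$-set, so a random block catches $\psi$ with probability at least
$$\frac1r\cdot\frac{\ell!}{\ell^\ell}\ge\frac1{re^\ell}\ge R^{-4}.$$
By Chernoff's inequality, the probability that fewer than $R^{42}/2$ blocks catch $\psi$ is at most $\exp(-R^{42}/8)$. There are at most $r^{N^2/2}\le\exp(R^{41}/2)$ colourings. Hence, with probability greater than $1/2$, every colouring is caught by at least $R^{42}/2$ blocks.

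A *conflict* is either a pair of blocks sharing three vertices, or four different blocks that contain, respectively, the four triples of some $4$-set. The expected number of conflicts is at most
$$M^2N^3(R/N)^6+M^4N^4(R/N)^{12}=R^{38}+R^{36}.$$
By Markov's inequality, there are at most $4R^{38}$ conflicts with probability at least $1/2$.

Fix an outcome with both properties, and delete one block from each conflict. No conflict remains. Since $4R^{38}<R^{42}/2$, every colouring is still caught by some block.

For each remaining block $(B,i,\chi)$, take all triples of $B$ on which $\chi$ is injective, and give them colour $i$. No triple lies in two blocks, so this defines a hypergraph $H$ on $[N]$ with a colouring $c$.

We claim that $H$ contains no $K_t^{(3)}$. Suppose that $K$ is the vertex set of one. In each $4$-subset of $K$, two triples lie in the same block, since there are no conflicts. That block contains the whole $4$-set. Two $4$-subsets sharing a triple must then lie in the same block, so all of $K$ lies in a single block $(B,i,\chi)$. Every triple of $K$ comes from this block, so $\chi$ is injective on $K$. This is impossible because $t>\ell$.

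Apply the gadget theorem to $(H,c)$ to obtain $\mathcal H$. Add a new vertex $w$ and all triples $\{w,x,y\}$ with distinct $x,y\in[N]$. Suppose the resulting hypergraph has an $r$-colouring with no monochromatic $K_t^{(3)}$. After permuting the colours, we may assume it agrees with $c$ on $H$. Let $\psi(xy)$ be the colour of $\{w,x,y\}$. Some remaining block catches $\psi$, and the corresponding $\ell$-set together with $w$ is a monochromatic $K_t^{(3)}$. This is a contradiction.

So the enlarged hypergraph is $r$-Ramsey, while $\mathcal H$ is not. Every minimal $r$-Ramsey subhypergraph of it therefore contains $w$, and the degree of $w$ is at most $\binom N2<R^{40}$.

The last assertion of Theorem 2 follows from the lower bound of [5] and the classical estimates $2^{\ell/2}\le R_r(\ell)\le r^{r\ell}$. ∎

## 6. What remains open

Theorem 1 does not decide whether $f(k)=2^{O(k)}$. The logarithm cannot be removed merely by taking a smaller field in our construction.

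To see this, let $\dim V=4k$ and fix a $5$-dimensional subspace $P\subseteq V$. Assign to each frame $v$ a point of the nonzero subspace $P\cap U_v^\perp$. This partitions the frames into fewer than $2q^4$ classes. By Lemma 3, the images of the frames in a $k$-clique span $V$, so no class contains a $K_k$. Colour the edges inside classes red and all other edges blue. If $2q^4\le k$, there is no monochromatic $K_k$. Thus $q$ must be at least a fixed power of $k$.

The proof of Theorem 1 is also specific to two colours, because Case 1 uses that a clique avoiding one colour is monochromatic. For three or more colours we do not improve the bound of Balogh and Samotij.
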